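\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
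\DeclareMathOperator{\Sur}{Surj}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ASp}{ASp}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Fundamental groups of curves and fibered 3-manifolds]{Finite quotients of fundamental groups of curves over finite fields and of fibered 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve over $\F_q$. We determine the distribution of the \'etale fundamental group $\pi_1(X)$, away from the characteristic, as $q$ and then the genus tend to infinity. Earlier non-abelian Cohen--Lenstra theorems concern a quotient in which a rational point is forced to split. For the whole group the moments are too large for the usual uniqueness theorems. We overcome this by proving a parity law for symplectic local systems on curves, which for coefficients of characteristic $2$ involves the fundamental class. We obtain an explicit limiting measure, both for curves and for random surface bundles over the circle, and we characterize the profinite groups that are limits of their fundamental groups. In particular, if $q-1$ is sufficiently divisible in terms of $n$, then curves over $\F_q$ and closed oriented $3$-manifolds with positive first Betti number realize exactly the same sets of finite quotients of order at most $n$.
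\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the finite quotients of the \'etale fundamental group $\pi_1(X)$ of a smooth projective geometrically connected curve $X$ over a finite field $\F_q$. We ask which combinations of finite groups can be prescribed to occur and not to occur as quotients, and how often each combination appears. Sawin and Wood \cite{SW1} answered these questions for closed oriented $3$-manifolds, using random Heegaard splittings. We answer them for curves over large finite fields. We also answer them for the manifolds which such curves most resemble, the surface bundles over the circle.

We keep track of two pieces of structure on $\pi_1(X)$: the degree map to $\Zh$, and the fundamental class, which is a linear form on third cohomology with coefficients in the roots of unity. These satisfy two duality conditions and one parity condition. For coefficients of characteristic $2$, the parity condition does not follow from Poincar\'e duality, and its proof for curves is the main arithmetic step of the paper.

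We construct an explicit probability measure $\nu_u$ on profinite groups with a surjection to $\Zh$. It depends on a parameter $u$, which plays the role of $q$, and its support is cut out by these three conditions. We prove that the fundamental group of a random curve of genus $g$ over $\F_q$ converges in distribution to $\nu_u$, when first $q$ tends to infinity while tending profinitely to $u$, and then $g$ tends to infinity. Random mapping tori converge to $\nu_1$. We do not treat the limit $g\to\infty$ with $q$ fixed, nor the $p$-part of the geometric fundamental group in a fixed characteristic $p$.

\subsection{A main result}

The full results are Theorems \ref{measure}, \ref{parity}, \ref{distribution} and \ref{closure}. We first give a consequence that can be read without any of the definitions. For a discrete or profinite group $\pi$, let $\cQ_n(\pi)$ be the set of isomorphism classes of (continuous) quotients of $\pi$ of order at most $n$.

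\begin{thm}\label{intro}
For every $n$ there is a positive integer $m$ with the following property. For every prime power $q\equiv1 \bmod m$ and every set $\cQ$ of isomorphism classes of finite groups, the following are equivalent.
\begin{enumerate}
\item[(a)] $\cQ=\cQ_n(\pi_1(X))$ for a smooth projective geometrically connected curve $X$ over $\F_q$.
\item[(b)] $\cQ=\cQ_n(\pi_1(M))$ for a closed connected oriented $3$-manifold $M$ with $b_1(M)>0$.
\item[(c)] $\cQ=\cQ_n(\pi_1(M))$ for a closed connected oriented hyperbolic $3$-manifold $M$ that fibers over the circle.
\end{enumerate}
\end{thm}

Thus, at any finite level, the analogy between curves over finite fields and $3$-manifolds becomes exact once there are enough roots of unity. The equivalence of (b) and (c) should be compared with the theorem of Jaikin-Zapirain \cite{JZ} that the set of \emph{all} finite quotients of $\pi_1(M)$ determines whether $M$ fibers.

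For (a) to imply (b), every restriction on the finite quotients of $3$-manifold groups must hold for curves. Here is the simplest instance of the parity law that this requires. It is an arithmetic form of Milnor's theorem \cite{Mi} that $S_3$ cannot act freely on a mod $2$ homology sphere.

\begin{thm}\label{intro-cubic}
Let $q$ be odd, and let $Y\to X$ be an \'etale cover of degree $3$ of smooth projective geometrically connected curves over $\F_q$. Let $x\in H^1(X,\F_2)$ be the class of its discriminant double cover. Then
\[\dim_{\F_2}\Pic^0(Y)(\F_q)[2]-\dim_{\F_2}\Pic^0(X)(\F_q)[2]\equiv\int_X x^3 \pmod 2.\]
\end{thm}

\subsection{Prior work}

The statistics of the abelianization of $\pi_1(X)$ go back to Friedman and Washington \cite{FW}, and Achter \cite{Ac} showed that they are affected by the roots of unity in $\F_q$. For hyperelliptic curves, Ellenberg, Venkatesh and Westerland \cite{EVW} were able to let the genus grow before $q$. Lipnowski and Tsimerman \cite{LT} recorded the action of Frobenius on the Tate module together with the Weil pairing.

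Lipnowski, Sawin and Tsimerman \cite{LST} found the distribution of the $\ell$-part of the class group, for odd $\ell\mid q-1$, by computing it jointly with two bilinear invariants and summing over these at the end. We use this technique. We also use their way of computing the refined moments, which is to show that the extra invariant is a homomorphism on the stabilizer of a surjection and to find its image.

In the non-abelian setting, Liu, Wood and Zureick-Brown \cite{LWZB} studied $\Gamma$-covers of $\PP^1$ away from the roots of unity. The closest result to ours is that of Sawin and Wood \cite{SW2}, who allow roots of unity, and who introduced the Artin--Verdier fundamental class as the non-abelian form of the invariants of \cite{LST}. They determine the distribution of the Galois group of the maximal unramified extension that is split over $\infty$ and has degree prime to $|\Gamma|$. They let the genus grow first, which is a harder order of limits than ours. On the other hand, the splitting condition removes the constant field extensions and makes the moments small enough to determine the distribution. Without it, one meets the moment sequence $Q^{k(k+1)/2}$, which belongs both to a distribution on even-dimensional $\F_Q$-vector spaces and to one on odd-dimensional spaces (see \cite[\S2.2]{Wo}). As in the work of Heath-Brown \cite{HB}, one then needs to know the parity.

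On the topological side, Dunfield and Thurston \cite{DT} computed the moments for random Heegaard splittings. Sawin and Wood \cite{SW1} refined these by the fundamental class, proved a parity law for $3$-manifolds, and obtained the limiting measure and its support. Our admissibility conditions and the shape of our formula follow theirs, and we use their parity law. Their random manifolds have $b_1=0$ with limiting probability one, so their theorem does not produce fibered manifolds.

Our parity law for curves is deduced from the topological one through the connectedness of moduli spaces of covers of large genus. Abdurrahman and Venkatesh \cite{AV} used a strategy of this kind for a different invariant, the square class of a central $L$-value, with coefficients of odd characteristic. The characteristic class in our formula is built from Poonen--Stoll classes \cite{PS}, which were attached to general theta groups by Morgan and Smith \cite{MS}. A semicharacteristic formula of a different kind over finite fields, with constant coefficients, appears in \cite{CSZ}.

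\subsection{Plan of the paper}

In Section \ref{s-groups} we define oriented fibered groups and admissibility, and we state Theorem \ref{measure}, which describes the measure $\nu_u$.

In Section \ref{s-statements} we attach such groups to curves and $3$-manifolds, and we state our results about them.

In Section \ref{s-surface} we study automorphisms of profinite surface groups and compute the moments.

In Section \ref{s-parity} we prove the parity law.

In Section \ref{s-inversion} we show that the moments and admissibility together determine the distribution.

In Section \ref{s-proofs} we deduce the main theorems, and in Section \ref{s-examples} we work out examples, including Theorem \ref{intro-cubic}.

\subsection{Reduction to split extensions}

One feature keeps the passage from moments to probabilities short. We need the probability that a surjection $\pi\to G$ lifts to none of a finite list of minimal extensions of $G$. A direct inclusion-exclusion would involve all extensions of $G$ by sums of irreducible modules. However, suppose that the list of modules is closed under duality and that none of the split extensions occurs. Then a non-split extension occurs exactly when its class pairs trivially with first cohomology under the fundamental class, and this is a condition on $G$ and its fundamental class alone. So, with the fundamental class fixed, we need only the moments of split extensions and of extensions with perfect kernel. Each of these is a short spectral sequence calculation.

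\section{Oriented fibered groups}\label{s-groups}

\subsection{The category of fibered groups}

Fix a set of primes $\Sigma$, put $\Z_\Sigma=\prod_{\ell\in\Sigma}\Z_\ell$, and fix $u\in\Z_\Sigma^\times$.

\begin{definition}
A \emph{fibered group} is a profinite group $G$ with a surjection $d\colon G\to\Zh$ whose kernel $N=N_G$ is pro-$\Sigma$. Morphisms are continuous homomorphisms commuting with $d$. We say $G$ has \emph{finite type} if $N$ is finite.

Let $\mu=\bigoplus_{\ell\in\Sigma}\Q_\ell/\Z_\ell$, with $x\in G$ acting by $u^{d(x)}$. An \emph{orientation} of $G$ is a homomorphism $\tau\colon H^3(G,\mu)\to\Q/\Z$. Orientations push forward along morphisms, and a surjection of oriented groups is required to carry one orientation to the other.
\end{definition}

A \emph{module} is a finite continuous $G$-module whose order is a product of primes in $\Sigma$. Its dual is $V^*=\Hom(V,\mu)$. For irreducible $V$ we put $\kappa_V=\End_G(V)$, $Q_V=|\kappa_V|$ and $h^j(G,V)=\dim_{\kappa_V}H^j(G,V)$.

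Since $\Zh$ has cohomological dimension one, there are exact sequences
\begin{equation}\label{wang}
0\to H^{j-1}(N,\mu)_G\to H^j(G,\mu)\to H^j(N,\mu)^G\to0 .
\end{equation}
The invariants and coinvariants of a finite $\Zh$-module have the same order. So for $G$ of finite type we may define
\begin{equation}\label{mG}
m(G):=\frac{|N|}{|H^3(N,\mu)^G|}=\frac{|N|\cdot|H^2(G,\mu)|}{|\Hom_G(N,\mu)|\cdot|H^3(G,\mu)|}.
\end{equation}
These numbers will be the moments of our measure.

\subsection{Theta groups}

A \emph{theta group} for a module $A$ is a central extension $1\to\mu\to\cH\to A\to1$ with a compatible continuous action of $G$. Let $\Theta_G(A)$ be the set of commutator pairings $A\times A\to\mu$ of theta groups. It is a group, by Baer sum.

\begin{definition}
Let $\kappa$ be a finite field of characteristic $\ell\in\Sigma$, and put $\kappa(1)=\kappa\otimes\mu[\ell]$. A \emph{theta module} over $\kappa$ is a finite $\kappa[G]$-module $V$ with an invariant nondegenerate alternating $\kappa$-bilinear form $\omega\colon V\times V\to\kappa(1)$ and a theta group $\cH$ whose commutator pairing is $\Tr_{\kappa/\F_\ell}\circ\,\omega$.
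\end{definition}

Suppose that $V$ is irreducible and $V\cong V^*$. The invariant pairings $b\colon V\times V\to\mu$ form a line over $\kappa_V$, and there is an automorphism $\iota$ of $\kappa_V$ with $b(\lambda x,y)=b(x,\iota(\lambda)y)$. Transposition is an $\iota$-semilinear involution of this line, so $\iota^2=1$. We call $V$ \emph{unitary} if $\iota\ne1$.

\begin{lemma}\label{theta}
We have $\Theta_G(A\oplus A')\cong\Theta_G(A)\oplus\Theta_G(A')\oplus\Hom_G(A,A'^*)$. Let $V$ be irreducible and $Q=Q_V$. If $V\not\cong V^*$ then $\Theta_G(V^k)=0$. If $V\cong V^*$ then
\[|\Theta_G(V^k)|=\begin{cases}Q^{k^2/2}&\text{if $V$ is unitary,}\\ Q^{k(k+1)/2}&\text{if $V$ can be made a theta module over $\kappa_V$,}\\ Q^{k(k-1)/2}&\text{otherwise.}\end{cases}\]
\end{lemma}

\begin{proof}
An invariant bilinear map $B$, used as a $2$-cocycle, defines a theta group with commutator pairing $B-B^T$. An alternating pairing on $A\oplus A'$ is determined by its two restrictions and its cross term, and by this remark every invariant cross term occurs. This proves the first claim and reduces the rest to $k=1$, where we may assume $V\cong V^*$.

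If $\iota\neq1$, the antisymmetric pairings are the fixed points of the semilinear involution $B\mapsto-B^T$. By Galois descent there are $Q^{1/2}$ of them, and all have the form $B-B^T$.

If $\iota=1$, the invariant pairings are $\Tr(c\,\omega)$, for a fixed $\kappa_V$-bilinear $\omega$ and $c\in\kappa_V$. Pulling back a theta group along $\lambda\colon V\to V$ multiplies $c$ by $\lambda^2$. Every element of $\kappa_V$ is a sum of squares, so $\Theta_G(V)$ is zero or the whole line. In the latter case every $\Tr(c\,\omega)$ is alternating, so $\omega$ is alternating and $V$ is a theta module.
\end{proof}

Let $V$ be a theta module of characteristic $2$, and let $L\subset V$ be a Lagrangian $\kappa$-subspace with stabilizer $G_L$. The preimage of $L$ in $\cH$ is abelian. As $\mu$ is divisible, its splittings form a torsor under $L^*=V/L$. Let $c_L\in H^1(G_L,V/L)$ be the class of this torsor, and let $\delta\colon H^1(G_L,V/L)\to H^2(G_L,L)$ be the connecting map.

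\begin{definition}\label{def-eps}
With $L$ running over representatives of the $G$-orbits of Lagrangians, put
\[\eps_V=\sum_L\cores_{G_L}^G(\delta c_L\cup c_L)\in H^3(G,\kappa(1)).\]
\end{definition}

By the double coset formula, $\eps_V$ is compatible with pullback along any homomorphism of groups. An orientation $\tau$ induces a map $H^3(G,\mu[2])\to\F_2$, and its $\kappa$-linear extension defines $\tau(\eps_V)\in\kappa$.

\subsection{Levels and admissibility}

Fix $n\geq1$. For a fibered group $G$, put $N_0=N$. Let $N_{j+1}$ be the intersection of $N_j$ and all the closed normal subgroups $K\subset N_j$ of $G$ for which $N_j/K$ is a minimal normal subgroup of $G/K$ of order at most $n$. Put $G^{[n]}=G/N_n$. We say $G$ has \emph{level $n$} if $N_n=1$.

The group $N_j/N_{j+1}$ is a product of minimal normal subgroups of $G/N_{j+1}$, and this property passes to quotients. By induction, a surjection of fibered groups therefore maps each term of this series onto the corresponding term. Hence $G^{[n]}$ is the largest level $n$ quotient of $G$, and level $n$ groups are closed under quotients and subdirect products. Level $n$ implies level $n+1$, and a group with $|N|\le n$ has level $n$. In particular, every homomorphism from $G$ to a group of order at most $n$ factors through $G^{[n]}$.

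We call $G$ \emph{small} if every $G^{[n]}$ has finite type. Topologically finitely generated groups are small. The set $\cP$ of isomorphism classes of small fibered groups is the inverse limit over $n$ of the countable sets of level $n$ groups of finite type. We give it the inverse limit topology.

A \emph{minimal extension} of $G$ is a surjection $E\to G$ whose kernel is a minimal normal subgroup of $E$. Suppose $G$ has level $n$ and finite type. Let $\cE_n(G)$ be the finite set of level $n$ minimal extensions with non-abelian kernel, up to isomorphism over $G$. Let $\cV_n(G)$ be the finite set of irreducible modules $V$ such that $V\rtimes G$ has level $n$.

If $\alpha\in H^2(G,V)$ defines a minimal extension $E_\alpha$ of level $n$, then $V\in\cV_n(G)$, because $V\rtimes G$ is a quotient of $E_\alpha\times_GE_\alpha$.

\begin{lemma}\label{dual-closed}
An irreducible module $V$ lies in $\cV_n(G)$ if and only if $|V|\le n$ and $N_{n-1}$ acts trivially on $V$. In particular, $\cV_n(G)$ is closed under $V\mapsto V^*$.
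\end{lemma}

\begin{proof}
Suppose that the $j$th term of the series of $V\rtimes G$ contains $V$, so that it equals $V\rtimes N_j$. The next term meets $V$ in $0$ or $V$. It meets $V$ in $0$ exactly when $|V|\le n$ and $V$ has a complement in $V\rtimes N_j$ that is normal in $V\rtimes G$. Such a complement exists exactly when $N_j$ acts trivially on $V$. The group $V\rtimes G$ has level $n$ if and only if this happens for some $j\le n-1$.
\end{proof}

\begin{definition}\label{def-adm}
A small oriented fibered group $(G,\tau)$ is \emph{admissible} if the following hold for every irreducible module $V$.
\begin{enumerate}
\item[(A1)] $h^1(G,V)-h^0(G,V)=h^1(G,V^*)-h^0(G,V^*)$.
\item[(A2)] For every nonzero $\alpha\in H^2(G,V)$ there is $\beta\in H^1(G,V^*)$ with $\tau(\alpha\cup\beta)\neq0$.
\item[(A3)] For every structure of theta module over $\kappa_V$ on $V$, the integer $h^0(G,V)+h^1(G,V)$ is even if $\kappa_V$ has odd characteristic, and reduces to $\tau(\eps_V)$ if $\kappa_V$ has characteristic $2$.
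\end{enumerate}
If $G$ has level $n$ and finite type, then $\tau$ is \emph{$n$-admissible} if (A1) and (A3) hold for $V\in\cV_n(G)$, and (A2) holds for those $\alpha$ such that $E_\alpha$ has level $n$.
\end{definition}

\begin{lemma}\label{adm-levels}
If $(G,\tau)$ is admissible, then the induced orientation of $G^{[n]}$ is $n$-admissible. Conversely, if $G$ is small and every $G^{[n]}$ has an $n$-admissible orientation, then $G$ has an admissible orientation.
\end{lemma}

\begin{proof}
The map $G\to G^{[n]}$ does not lift surjectively to any minimal extension of level $n$. For split extensions this says that $H^1(G^{[n]},V)=H^1(G,V)$ for $V\in\cV_n(G^{[n]})$. For non-split extensions it says that a nonzero $\alpha$ with $E_\alpha$ of level $n$ stays nonzero in $H^2(G,V)$. This proves the first claim.

The same argument shows that, for $n'\geq n$, an $n'$-admissible orientation of $G^{[n']}$ induces an $n$-admissible orientation of $G^{[n]}$. Each $G^{[n]}$ has finitely many orientations. So in the situation of the second claim there is a compatible system of $n$-admissible orientations, and this is an orientation of $G$. Any given $V$, $\alpha$ or theta structure comes from $G^{[n]}$ for all large $n$. For all large $n$ we also have that $V\in\cV_n(G^{[n]})$ and that $E_\alpha$ has level $n$. So this orientation is admissible.
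\end{proof}

\subsection{Varying the parameter}\label{ss-vary}

For a fixed $G$ of finite type, the notions above are locally constant in $u$. This is clear for $V^*$ and $m(G)$. If $\ell A=0$, then a theta group for $A$ is determined by its subgroup of elements killed by $\ell^2$, which is a central extension of $A$ by $\mu[\ell^2]$. So theta groups and $\eps_V$ depend only on $u\bmod\ell^2$.

By \eqref{wang}, the groups $H^2(G,\mu)$ and $H^3(G,\mu)$ are killed by $a=|N|^2$. The Kummer sequences therefore identify $H^3(G,\mu)$ with the image of $H^3(G,\mu[r])\to H^3(G,\mu[r'])$ whenever $a\mid r$ and $ar\mid r'$. Thus, if $u_i\to u$, the orientations of $G$ for $u_i$ and for $u$ are identified for large $i$. This identification is compatible with any given morphism, and it preserves $n$-admissibility. We use it without further comment.

\subsection{The measure $\nu_u$}

For an irreducible module $V$ with $Q=Q_V$, put
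\[w_V=\begin{cases}\prod_{i\geq1}(1-Q^{-i})&\text{if }V\not\cong V^*,\\ \prod_{i\geq1}(1+Q^{1/2-i})^{-1}&\text{if $V$ is unitary,}\\ \prod_{i\geq1}(1+Q^{-i})^{-1}&\text{otherwise.}\end{cases}\]
Let $E\to G$ be a minimal extension with non-abelian kernel $P$, and let $\Aut_G(E)$ be its group of automorphisms over $G$. Put
\[\lambda_E(\tau)=\frac{|P|\cdot|H^2(P,\mu)^G|}{|\Aut_G(E)|}\]
if $\tau$ is the pushforward of an orientation of $E$, and put $\lambda_E(\tau)=0$ otherwise.

\begin{thm}\label{measure}
There is a unique Borel probability measure $\nu_u$ on $\cP$ such that, for every $n$ and every $G$ of level $n$ and finite type,
\begin{equation}\label{formula}
\nu_u\{\pi:\pi^{[n]}\cong G\}=\frac{m(G)}{|\Aut(G)|}\prod_{\{V,V^*\}\subset\cV_n(G)}w_V\sum_{\tau\ n\text{\rm -admissible}}\ \prod_{E\in\cE_n(G)}e^{-\lambda_E(\tau)}.
\end{equation}
Here the first product has one factor for each orbit of $V\mapsto V^*$. The support of $\nu_u$ is the set of groups that have an admissible orientation.
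\end{thm}

\section{Definitions and statements of results for curves and 3-manifolds}\label{s-statements}

\subsection{The oriented group of a curve or a $3$-manifold}

Unless we say otherwise, curves are smooth, projective and geometrically connected, and $3$-manifolds are closed, connected and oriented.

Let $X$ be either a curve over $\F_q$ or a $3$-manifold with a surjection $\pi_1(X)\to\Z$. In both cases the profinite fundamental group surjects onto $\Zh$. For a curve we normalize this map by sending the arithmetic Frobenius to $1$. Let $\pi(X)$ be the small fibered group obtained by replacing the kernel with its maximal pro-$\Sigma$ quotient. If $\Sigma$ contains all primes, then $\pi(X)$ is the whole profinite fundamental group.

Take $u=1$ for a manifold. For a curve whose characteristic is not in $\Sigma$, take $u=q$ and identify $\mu$ with the corresponding group of roots of unity. We use the following standard facts for a module $V$.
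\begin{itemize}
\item There is a trace $\int_X\colon H^3(X,\mu)\to\Q/\Z$, which makes $H^j(X,V)$ and $H^{3-j}(X,V^*)$ dual.
\item The Euler characteristic of $H^*(X,V)$ is zero.
\item The map $H^j(\pi(X),V)\to H^j(X,V)$ is bijective for $j\le1$ and injective for $j=2$.
\end{itemize}
The trace defines an orientation of $\pi(X)$, and these facts give (A1) and (A2). A different identification of the roots of unity multiplies the orientation by a unit, which affects none of our statements.

\subsection{The parity law}

For a local system $V$ of $\kappa$-vector spaces on a possibly disconnected $X$, the \emph{semicharacteristic} is
\[s(X,V)=\dim_\kappa H^0(X,V)+\dim_\kappa H^1(X,V)\in\Z/2 .\]

\begin{thm}\label{parity}
Let $X$ be a $3$-manifold or a curve over $\F_q$. Let $V$ be a theta module for $\pi_1(X)$ of characteristic $\ell$, where $\ell\nmid q$ in the case of a curve. Then $s(X,V)=0$ if $\ell$ is odd, and $s(X,V)=\int_X\eps_V$ if $\ell=2$.
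\end{thm}

For a manifold the action on $\mu$ is trivial, and no map to $\Z$ is needed. In that case the theorem is a reformulation of a result of \cite{SW1}. For curves and odd $\ell$ it follows from Deligne's formula for the constant in the functional equation. The new case is that of curves with $\ell=2$.

\begin{cor}\label{is-adm}
The oriented fibered group $\pi(X)$ is admissible.
\end{cor}

\subsection{Statements of results}

Let $X_{g,q}$ be a random curve of genus $g$ over $\F_q$, with each isomorphism class weighted by the inverse of its number of automorphisms.

For each $g$, fix a finite generating set, containing the identity, of the mapping class group of a closed oriented surface of genus $g$. Let $M_{g,L}$ be the mapping torus of a uniformly random word of length $L$ in these generators.

\begin{thm}\label{distribution}
Let $G$ have level $n$ and finite type, and put $U=\{\pi\in\cP:\pi^{[n]}\cong G\}$.
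\begin{enumerate}
\item If $q_i\to\infty$ are prime powers with $q_i\to u$ in $\Z_\Sigma$, then
\[\lim_{g\to\infty}\limsup_{i\to\infty}\big|\Prob(\pi(X_{g,q_i})\in U)-\nu_u(U)\big|=0.\]
\item We have $\displaystyle\lim_{g\to\infty}\lim_{L\to\infty}\Prob(\pi(M_{g,L})\in U)=\nu_1(U)$.
\end{enumerate}
\end{thm}

In (1) we may take $\Sigma$ to be the set of all primes, in which case the characteristic tends to infinity. We may also fix the characteristic $p$ and let $\Sigma$ consist of all the other primes.

\begin{thm}\label{closure}
Let $q_i\to\infty$ be prime powers with $q_i\to u$ in $\Z_\Sigma$. A group $G\in\cP$ is the limit of a sequence $\pi(X_i)$, with $X_i$ a curve over $\F_{q_i}$, if and only if $G$ has an admissible orientation. For $u=1$, this is also equivalent to $G$ being a limit of groups $\pi(M)$ of hyperbolic mapping tori.
\end{thm}

\section{Random automorphisms of surface groups}\label{s-surface}

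\subsection{The model}

Let $g\geq3$, and let $S$ be the pro-$\Sigma$ completion of the fundamental group of a closed oriented surface of genus $g$. It has cohomological dimension at most $2$, and $H_2(S,\Z_\Sigma)$ is free on the fundamental class $[S]$. Let $\Gamma\subset\Aut(S)$ be the closure of the image of the based mapping class group.

Suppose $\phi\in\Aut(S)$ has \emph{multiplier} $u$, meaning that $\phi_*[S]=u[S]$. Put $\pi_\phi=S\rtimes_\phi\Zh$. Then $H^3(\pi_\phi,\mu)=H^2(S,\mu)$, and evaluation on $[S]$ orients $\pi_\phi$. If $\phi$ is a mapping class, or the Frobenius of a curve with a rational base point, then $\pi_\phi$ is the oriented group of Section \ref{s-statements}, up to an irrelevant unit.

Let $G$ have finite type. A morphism $\pi_\phi\to G$ is a pair $(f,t)$, where $f\colon S\to N$ is a homomorphism, $t\in d^{-1}(1)$, and $f\circ\phi=tft^{-1}$. We write $\tau(\phi,f,t)$ for the orientation it induces on $G$. We write $\Gamma_f$ for the stabilizer of $f$ in $\Gamma$.

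We will use the following theorem of Dunfield and Thurston \cite[\S6]{DT}, which builds on work of Livingston \cite{Li}.

\begin{thm}\label{DT}
Let $N$ be a finite $\Sigma$-group. If $g$ is large in terms of $N$, then $f\mapsto f_*[S]$ is a bijection from the set of $\Gamma$-orbits of surjections $S\to N$ to $H_2(N,\Z)$.
\end{thm}

Each $z\in H_3(N,\Z)$ defines an orientation $i_*z$ of $G$, by restriction to $N$ followed by evaluation on $z$.

\begin{lemma}\label{additive}
Let $f\colon S\to N$ be a surjection. There is a continuous homomorphism $b_f\colon\Gamma_f\to H_3(N,\Z)$ with the following properties.
\begin{enumerate}
\item If $\gamma\in\Gamma_f$ is a mapping class, then $b_f(\gamma)$ is the class of its mapping torus, mapped to $BN$ by $f$ on the fiber and trivially on the circle through the base point.
\item For every morphism $(f,t)\colon\pi_\phi\to G$ and every $\gamma\in\Gamma_f$,
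\[\tau(\phi\gamma,f,t)=\tau(\phi,f,t)+i_*b_f(\gamma).\]
\item If $g$ is large in terms of $N$, then $b_f$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $b_f(\gamma)$ to be the image of the fundamental class of $S\rtimes_\gamma\Zh$ under the map to $N$ that is $f$ on $S$ and trivial on $\Zh$. Then (1) holds.

Choose topological generators $\gamma_1,\dots,\gamma_r$ of the open subgroup $\Gamma_f$. Let the free profinite group $F$ on $a,a_1,\dots,a_r$ act on $S$ through $\phi,\gamma_1,\dots,\gamma_r$. Extend $f$ to $S\rtimes F\to G$ by $a\mapsto t$ and $a_j\mapsto1$. Since $F$ has cohomological dimension one and acts trivially on $H^2(S,\mu)$, we have
\[H^3(S\rtimes F,\mu)=H^1(F,H^2(S,\mu))\subset\Hom(F,\Q/\Z).\]
So a class in $H^3(G,\mu)$ defines a continuous homomorphism on $F$. Its value at $w$ is the integral of the pullback of the class to $S\rtimes_w\Zh$. Taking $w=aw'$, with $w'$ in the closed subgroup generated by the $a_j$, gives (2). The same argument, with $a$ omitted and $N$ in place of $G$, shows that $b_f$ is a continuous homomorphism.

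For (3), represent $z\in H_3(N,\Z)=\Omega_3(BN)$ by a $3$-manifold $M$ with $\pi_1(M)\to N$ surjective. Choose a Heegaard splitting $M=H_1\cup H_2$ of large genus $k$. For large $k$ the group $\Aut(F_k)$ is transitive on the surjections from the free group $F_k$ to $N$. Every automorphism of $F_k$ is induced by a diffeomorphism of the handlebody fixing a boundary disc. So there is an orientation-reversing based diffeomorphism $H_1\to H_2$ compatible with the two maps to $BN$.

On the Heegaard surface this diffeomorphism is a mapping class $\gamma_0$, and $\gamma_0$ fixes the induced surjection $f_0$ onto $N$. By cutting and pasting along the surface, $M$ is bordant over $BN$ to the disjoint union of the double of $H_1$ and the mapping torus of $\gamma_0^{\pm1}$. The double bounds $H_1\times[0,1]$. Hence $b_{f_0}(\gamma_0)=\pm z$.

The class of $f_0$ in $H_2(N,\Z)$ is zero. So by Theorem \ref{DT}, for large $g$ every surjection $f$ is equivalent to a connected sum of $f_0$ with a surjection of genus $g-k$. Isotope $\gamma_0$ to fix a disc and extend it by the identity. The resulting mapping torus is bordant over $BN$ to that of $\gamma_0$, so $z$ lies in the image of $b_f$. There are finitely many $z$, which proves (3).
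\end{proof}

\subsection{Moments}

\begin{prop}\label{moments}
Let $(G,\tau)$ have finite type, and let $g$ be large in terms of $N$. Let $\theta\in\Aut(S)$ have multiplier $u$, and let $\phi$ be Haar random in $\theta\Gamma$. Then
\[\E\,|\Sur(\pi_\phi,(G,\tau))|=m(G).\]
\end{prop}

\begin{proof}
By \eqref{wang}, restricting an orientation to $H^2(N,\mu)_G$ gives a class $h\in H_2(N,\Z)$ with $t_*h=uh$ for all $t\in d^{-1}(1)$. The orientations with a given $h$ form a coset of $i_*H_3(N,\Z)$, and this group has order $|H^3(N,\mu)^G|$. The class attached to $\tau(\phi,f,t)$ is $f_*[S]$.

Let $h$ be the class attached to $\tau$, and let $O$ be the $\Gamma$-orbit of surjections of class $h$. Only pairs $(f,t)$ with $f\in O$ can contribute. For such a pair, $f\circ\theta$ and $tft^{-1}$ both have class $uh$. So they lie in the same orbit, which has size $|O|$. Hence $f\circ\phi=tft^{-1}$ with probability $1/|O|$.

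Given this event, $\phi$ is Haar random in a coset of $\Gamma_f$. By Lemma \ref{additive}, $\tau(\phi,f,t)$ is then uniform among the orientations of class $h$. Summing over the $|O|\cdot|N|$ pairs $(f,t)$ gives $m(G)$.
\end{proof}

\subsection{Monodromy of the universal curve}\label{ss-monodromy}

Let $K$ be a field whose characteristic is not in $\Sigma$. The fundamental group of the moduli stack $\cM_{g,1}$ over $K$ acts on the pro-$\Sigma$ fundamental group of a geometric fiber of the universal pointed curve. For a suitable identification of this group with $S$, the geometric monodromy group is $\Gamma$.

In characteristic zero this is Riemann's existence theorem. In positive characteristic, let $S'$ be an open fully invariant subgroup of $S$. By specialization, the geometric monodromy group in $\Out(S/S')$ is contained in the one in characteristic zero. By \cite[Theorem 5.13]{DM}, the stack of curves with Teichm\"uller structure of level $S/S'$ has the same number of geometric components in both characteristics. So the two groups are equal. The inner automorphisms come from the fibers of $\cM_{g,1}\to\cM_g$.

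We identify $\Z_\Sigma(1)$ with $\Z_\Sigma$ so that the fundamental class of the chosen fiber is $[S]$. We need two consequences.

\begin{enumerate}
\item[(M1)] For $\sigma\in\Gal(K^{\rm sep}/K)$ there is a coset $\theta_\sigma\Gamma=\Gamma\theta_\sigma$, whose multiplier is the cyclotomic character of $\sigma$, with the following property. For every pointed curve of genus $g$ over $K$, the pro-$\Sigma$ geometric fundamental group can be identified with $S$, preserving fundamental classes, so that $\sigma$ acts by an element of $\theta_\sigma\Gamma$.
\item[(M2)] Let $\Sigma$ be finite, let $K=\F_q$, and let $\sigma$ be Frobenius. Consider a bounded function on $\theta_\sigma\Gamma$ that is invariant under conjugation by $\Gamma$ and under right multiplication by an open subgroup $\Gamma'\subset\Gamma$. Its average over $\cM_{g,1}(\F_q)$ is its Haar average plus $O(q^{-1/2})$. The implied constant depends only on $g$, $\Sigma$, $\Gamma'$ and the bound.
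\end{enumerate}
Here (M2) is the Chebotarev theorem in families \cite[Theorem 9.7.13]{KS}, applied to the scheme of tricanonically embedded pointed curves.

\begin{cor}\label{curve-moments}
Let $\Sigma$ be finite, let $(G,\tau)$ have finite type, and let $g$ be large in terms of $N$. If $q_i\to\infty$ and $q_i\to u$, then $\E\,|\Sur(\pi(X_{g,q_i}),(G,\tau))|\to m(G)$. If $u=1$, the same holds for $M_{g,L}$ as $L\to\infty$.
\end{cor}

\begin{proof}
The function $\phi\mapsto|\Sur(\pi_\phi,(G,\tau))|$ is bounded by $|N|^{2g+1}$. By Lemma \ref{additive} it is right invariant under $\Gamma'=\bigcap_f\ker b_f$, which does not depend on $q$. So for pointed curves the claim follows from (M2) and Proposition \ref{moments}. Every curve has $q+O_g(\sqrt q)$ rational points, so forgetting the point does not change the limit.

For mapping tori, the function factors through a finite quotient of the mapping class group, and the random walk equidistributes in this quotient.
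\end{proof}

\section{Compatibility between parity and the fundamental class}\label{s-parity}

The aim of this section is to prove Theorem \ref{parity}. Duality alone is not enough. Swan \cite{Sw} constructed a free action of $S_3$ on a finite complex homotopy equivalent to $S^3$, and the quotient violates the theorem for the module $\F_2^2$ of Section \ref{s-examples}. We first show that duality does suffice when there is an invariant Lagrangian. We then reduce to that case by a cover of odd degree.

If $X$ is a possibly disconnected curve over $\F_q$, with base change $\ol X$ to $\ol\F_q$, then the Hochschild--Serre sequence gives
\begin{equation}\label{s-fixed}
s(X,V)\equiv\dim_\kappa H^1(\ol X,V)^{\rm Frob}\pmod2 .
\end{equation}
The same formula holds for a mapping torus, with the fiber and the monodromy in place of $\ol X$ and Frobenius.

\subsection{Modules with an invariant Lagrangian}

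\begin{lemma}\label{PS}
Let $X$ be a $3$-manifold or a curve over a finite field of odd characteristic. Let $V$ be a theta module of characteristic $2$, and suppose that the Lagrangian $L$ is stable under $\pi=\pi_1(X)$. Then $s(X,V)=\int_X\delta c_L\cup c_L$.
\end{lemma}

\begin{proof}
Put $c=c_L$. Define the $\kappa$-bilinear form $\langle x,y\rangle=\int_X\delta x\cup y$ on $H^1(X,V/L)$. By duality, its rank $r$ is the rank of $\delta\colon H^1(X,V/L)\to H^2(X,L)$. The long exact sequence gives
\[s(X,V)\equiv s(X,L)+s(X,V/L)+r.\]
Since $V/L=L^*$, the first two terms on the right add up to the Euler characteristic of $L$, which is zero. So $s(X,V)\equiv r$.

Let $x$ be a cocycle with values in $V/L$, and put
\[E=\{(v,\gamma)\in V\rtimes\pi: v\bmod L=x(\gamma)\}.\]
This is an extension of $\pi$ by $L$ with class $\delta x$. Its preimage in $\cH\rtimes\pi$ defines a class in $H^2(E,\mu)$ that vanishes on $L$. The image of this class in $H^1(\pi,L^*)$ is the class of the torsor of splittings over $L$, with $E$ acting by conjugation. That class is $c+x$. So $c+x$ is killed by the differential $d_2\colon H^1(\pi,L^*)\to H^3(\pi,\mu)$. Up to sign, this differential is cup product with the extension class \cite[Theorem 2.4.4]{NSW}. Hence $\Tr\langle x,x+c\rangle=0$.

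Replacing $x$ by $\lambda x$ gives
\[\Tr(\lambda^2\langle x,x\rangle)=\Tr(\lambda\langle x,c\rangle)=\Tr(\lambda^2\langle x,c\rangle^2)\qquad(\lambda\in\kappa).\]
So $\langle x,x\rangle=\langle x,c\rangle^2$ for all $x$. Polarizing shows that the form is symmetric, and taking $x=c$ shows that $\langle c,c\rangle\in\{0,1\}$.

Now pass to the quotient by the radical, which has dimension $r$. If $\langle c,c\rangle=1$, then $c^\perp$ is a nondegenerate alternating hyperplane, so $r$ is odd. If $\langle c,c\rangle=0$, then $c^\perp/\kappa c$ is a nondegenerate alternating space of dimension $r$ or $r-2$, so $r$ is even.
\end{proof}

Let $V$ be any theta module of characteristic $2$, and let $Y\to X$ be the finite cover that parametrizes its Lagrangians. The degree of this cover is $\prod_{i=1}^{\dim V/2}(|\kappa|^i+1)$, which is odd. Corestriction is compatible with the traces. So Lemma \ref{PS}, applied to each component of $Y$, gives
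\begin{equation}\label{eps-Y}
\int_X\eps_V=s(Y,V).
\end{equation}
Thus, for $\ell=2$, Theorem \ref{parity} says that $s(Y,V)=s(X,V)$.

\subsection{The case of $3$-manifolds}

Suppose $\ell=2$. The elements of order dividing $4$ in $\cH$ form the Heisenberg extension of $V$ by $\Z/4$. This is because a central extension of $V$ by a divisible group is determined by its commutator pairing. So a theta structure is a lift of the monodromy to the affine symplectic group $\ASp_\kappa(V)$ of \cite{SW1}.

For \emph{irreducible} symplectic $V$, \cite[Theorem 1.1(3),(4)]{SW1} states the following. If $\ell$ is odd, then $\dim_\kappa H^1(X,V)$ is even. If $\ell=2$ and the monodromy lifts to $\ASp_\kappa(V)$, then this dimension is congruent to $\int_Xc_V$, for a universal class $c_V\in H^3(\ASp_\kappa(V),\F_2)$.

We can remove the irreducibility hypothesis. Since $\dim V$ is even, $s(X,V)$ is the parity of $\dim_\kappa Z^1(\pi_1(X),V)$. Hence neither $s(X,V)$ nor $\int_Xc_V$ changes under connected sum with $S^1\times S^2$, whatever the holonomy along the new circle. After finitely many such sums the monodromy surjects onto $\Sp_\kappa(V)$, and so is irreducible.

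Thus, for all $V$, we have $s(X,V)=0$ if $\ell$ is odd and $s(X,V)=\int_Xc_V$ if $\ell=2$. The second formula shows that $s$ is unchanged by covers of odd degree. With \eqref{eps-Y}, this proves Theorem \ref{parity} for $3$-manifolds.

\subsection{The case of curves with $\ell$ odd}

Let $F$ be the geometric Frobenius, let $g$ be the genus of $X$, and let $\sum a_xx$ be a canonical divisor. For a $\kappa$-local system $V$ of rank $r$, Deligne's functional equation modulo $\ell$ \cite[Th\'eor\`eme 7.11]{De} and the trace formula give
\[\prod_{j=0}^2\det\big(-F\mid H^j(\ol X,V)\big)^{(-1)^{j+1}}=q^{r(g-1)}\prod_x\det(F_x\mid V)^{a_x}.\]
In our case $\det V=\kappa(r/2)$, so the right side is $1$. The factors with $j=0$ and $j=2$ cancel by duality. So $\det(-F)=1$ on $H^1(\ol X,V)$.

Frobenius preserves the nondegenerate symmetric cup product form on $H^1(\ol X,V)$. An orthogonal transformation in odd characteristic satisfies $\det(-F)=(-1)^{\dim\ker(F-1)}$. So $s(X,V)=0$ by \eqref{s-fixed}.

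\subsection{Dickson invariants}

From now on $\kappa$ has characteristic $2$. Let $H$ be a $\kappa$-vector space of even dimension with a nondegenerate symmetric bilinear form $B$. Let $\fq\colon H\to\Q/\Z$ satisfy
\[\fq(x+y)-\fq(x)-\fq(y)=\tfrac12\Tr B(x,y).\]
Call a $\kappa$-subspace \emph{singular} if $\fq$ vanishes on it. Then $B$ vanishes on it too. For a $\kappa$-linear automorphism $\phi$ of $H$ preserving $\fq$, put $D(\phi)=\dim_\kappa H^\phi\bmod2$.

The next lemma rests on a standard argument with three Lagrangians (compare \cite[\S2]{KMR}). We include the proof because $\fq$ may take values of order $4$.

\begin{lemma}\label{dickson}
The map $D$ is a homomorphism. If $\phi$ preserves a singular subspace $\Lambda$, then $D(\phi)\equiv\dim_\kappa(\Lambda^\perp/\Lambda)^\phi$.
\end{lemma}

\begin{proof}
Let $L_1,L_2,L_3$ be singular subspaces of dimension $k$ in a space of this kind of dimension $2k$. Write $d_{ij}$ and $d_{123}$ for the dimensions of their intersections. We claim that
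\begin{equation}\label{three}
d_{12}+d_{13}+d_{23}\equiv k\pmod2 .
\end{equation}
Put $U=(L_1+L_2)\cap L_3$. Then $U^\perp=(L_1\cap L_2)+L_3$, so $\dim U=k-d_{12}+d_{123}$. Write elements of $U$ as $x=x_1+x_2$ with $x_i\in L_i$, and define $[x,y]=B(x_1,y)$. This is well defined. It is alternating, because for all $\lambda\in\kappa$,
\[\tfrac12\Tr(\lambda^2B(x_1,x_2))=\fq(\lambda x)-\fq(\lambda x_1)-\fq(\lambda x_2)=0.\]
Its radical consists of the $x$ with $x_1\in U^\perp$. This is $(L_1\cap L_3)+(L_2\cap L_3)$, of dimension $d_{13}+d_{23}-d_{123}$. The rank of an alternating form is even, which gives \eqref{three}.

Now work in $H\oplus H$ with the function $\fq(x)-\fq(y)$. Applying \eqref{three} to the graphs of $1$, $\phi$ and $\phi\gamma$ gives $D(\phi\gamma)=D(\phi)+D(\gamma)$.

For the second claim, apply \eqref{three} to the graphs of $1$ and $\phi$ and to the subspace
\[\{(x,y)\in\Lambda^\perp\times\Lambda^\perp:x-y\in\Lambda\}.\]
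The three intersections have dimensions $\dim H^\phi$, $\dim\Lambda^\perp$ and $\dim\Lambda+\dim(\Lambda^\perp/\Lambda)^\phi$. Since $\dim\Lambda+\dim\Lambda^\perp=\dim H$, the claim follows.
\end{proof}

We apply this to $H=H^1(S,V)$, where $V$ is a theta module for $G$ and $S$ acts through a surjection $f\colon S\to N$. Its dimension is $(2g-2)\dim V+2\dim V^N$, which is even. The form $B$ is the cup product. The function $\fq$ is the connecting map $H^1(S,V)\to H^2(S,\mu)\subset\Q/\Z$ of the theta group. It satisfies the required identity by a result of Zarhin, see \cite[Proposition 2.9]{PR}.

If $(f,t)\colon\pi_\phi\to G$ is a morphism, then the pair $(\phi,t)$ acts on $H$ and preserves $\fq$. So does the pair $(\gamma,1)$ for $\gamma\in\Gamma_f$. We write $D(\phi)$ and $D(\gamma)$ for the resulting invariants. We have
\begin{equation}\label{D-gamma}
D(\gamma)=(i_*b_f(\gamma))(\eps_V)\qquad(\gamma\in\Gamma_f).
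\end{equation}
Indeed, for a mapping class this is Theorem \ref{parity} for its mapping torus, and both sides are continuous in $\gamma$.

\subsection{The case of curves with $\ell=2$}

\begin{prop}\label{same-degree}
Let $X$ be a curve over $\F_q$, of odd characteristic $p$, and let $V$ be a theta module of characteristic $2$. If $X_1,X_2\to X$ are possibly disconnected finite \'etale covers of the same degree, then $s(X_1,V)=s(X_2,V)$.
\end{prop}

Taking $X_1=Y$ and $X_2$ a disjoint union of copies of $X$ gives $s(Y,V)=s(X,V)$. By \eqref{eps-Y}, this completes the proof of Theorem \ref{parity}.

\begin{proof}
Let $W$ be the ring of Witt vectors of $\F_q$, let $K$ be its fraction field, and let $\sigma\in\Gal(\ol K/K)$ lift Frobenius. Only the $2$-primary part of $\mu$ matters for $\cH$. So we may take $\Sigma$ to be the set of all primes and $u$ to be the cyclotomic character of $\sigma$, which equals $q$ away from $p$.

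Let $G$ be the image of $\pi_1(X)$ in $\Aut(\cH)\times\Zh$, where $\cH$ is taken to be $2$-primary. It is a fibered group of finite type. Fix $t\in G$ of degree $1$. We regard a homomorphism from a fundamental group to $G$ over $\Zh$ as a $G$-torsor whose pushout to $\Zh$ is identified with the constant field extension. Each $X_j$ carries such a torsor, pulled back from $X$. Give $\PP^1_{\F_q}$ the torsor on which Frobenius acts by $t$.

\medskip\noindent\emph{Step 1: nodal curves.}
The fundamental group of each component of $X_1$ or $X_2$ has open image in $G$. Choose $m_0$ so that $t^{m_0}$ is central and lies in all these images. By the Chebotarev theorem, for every large multiple $m$ of $m_0$, each component has a closed point of degree $m$ over $\F_q$ with Frobenius $t^m$. We form a nodal curve $Z_j$ over $\F_q$ from $X_j\sqcup\PP^1$ by the following gluings, always at distinct closed points of large degree.
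\begin{itemize}
\item Glue one such point of each component of $X_j$ to a closed point of $\PP^1$ of the same degree. The two torsors are isomorphic there, so we can glue them too.
\item For each $y\in N$, glue two closed points of $\PP^1$ of the same degree, divisible by $m_0$. Glue the torsor using $y$.
\item Glue one more pair of closed points of $\PP^1$, of any large degree $m'$, and glue the torsor by the identity. This raises the arithmetic genus by $m'$.
\end{itemize}
Then $Z_j$ is geometrically connected, and the resulting map $\pi_1(\ol Z_j)\to N$ is surjective. By the last step we may arrange that $Z_1$ and $Z_2$ have the same arithmetic genus $g$, large enough for Theorem \ref{DT}.

\medskip\noindent\emph{Step 2: smoothing.}
Deformations of nodal curves are unobstructed, and the singular ones form a divisor in the versal deformation \cite[\S1]{DM}. So $Z_j$ is the special fiber of a flat projective curve over $W$ whose generic fiber $C_j$ is smooth of genus $g$. A rational point of $\PP^1$ lifts to a section. Let $\ol C_j$ be the base change of $C_j$ to $\ol K$.

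The specialization map $\pi_1(\ol C_j)\to\pi_1(\ol Z_j)$ is surjective \cite[X, Corollaire 2.4]{SGA1}, and it intertwines $\sigma$ with Frobenius. By (M1) we obtain $\phi_j\in\theta_\sigma\Gamma$ and surjections $(f_j,t)\colon\pi_{\phi_j}\to G$ that factor through $\pi_1(Z_j)$.

\medskip\noindent\emph{Step 3: fundamental classes.}
For $r$ prime to $p$, the group $H^2(\ol Z_j,\mu[r])$ is generated by the classes of smooth points, and these points lift to sections. So the integral of a class over $\ol C_j$ is the sum of its integrals over the components of the normalization of $\ol Z_j$. The component $\PP^1$ contributes nothing for classes that come from $\pi_1(\ol Z_j)$. Thus
\begin{equation}\label{sum}
\int_{\ol C_j}\xi=\int_{\ol X_j}\xi\qquad\text{for }\xi\in H^2(\pi_1(\ol Z_j),\mu[r]).
\end{equation}

If $\xi$ is pulled back from $N$, then the right side is $\deg(X_j/X)\int_{\ol X}\xi$, which does not depend on $j$. At the prime $p$, Artin--Schreier theory gives $H^2(\pi_1(\ol Z_j),\Q_p/\Z_p)\subset H^2(\ol Z_j,\Q_p/\Z_p)=0$. Therefore
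\begin{equation}\label{same-h}
f_{1*}[S]=f_{2*}[S]\quad\text{in }H_2(N,\Z).
\end{equation}

The group $\pi_1(\ol Z_j)$ is the free profinite product of a free group and the fundamental groups of the components of the normalization. So it has cohomological dimension at most $2$. By the Hochschild--Serre sequence, the pullback of $\eps_V$ to $\pi_1(Z_j)$ therefore comes from $H^2(\pi_1(\ol Z_j),\kappa(1))$. Now \eqref{sum} gives $\tau(\phi_j,f_j,t)(\eps_V)=\int_{X_j}\eps_V=\deg(X_j/X)\int_X\eps_V$. Therefore
\begin{equation}\label{same-eps}
\tau(\phi_1,f_1,t)(\eps_V)=\tau(\phi_2,f_2,t)(\eps_V).
\end{equation}

\medskip\noindent\emph{Step 4: we have $D(\phi_j)=s(X_j,V)$.}
Since specialization is surjective, $I=H^1(\ol Z_j,V)$ is a subspace of $H=H^1(\ol C_j,V)$. Let $\widetilde Z=\ol X_j\sqcup\PP^1$ be the normalization of $\ol Z_j$, and let $e$ be the number of nodes of $\ol Z_j$. There is an exact sequence
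\[0\to V^N\to H^0(\widetilde Z,V)\to V^{e}\to I\to H^1(\widetilde Z,V)\to0 .\]
Let $\Lambda$ be the kernel of the last map. It is stable under $\phi_j$. By \eqref{sum} and the naturality of $\fq$ and $B$, the subspace $\Lambda$ is singular and orthogonal to $I$.

Let $\chi$ be the Euler characteristic of $\widetilde Z$, so that $2g-2=2e-\chi$. Then
\begin{align*}
\dim\Lambda&=e\dim V-\dim H^0(\widetilde Z,V)+\dim V^N,\\
\dim I/\Lambda&=-\chi\dim V+2\dim H^0(\widetilde Z,V),\\
\dim H&=(2e-\chi)\dim V+2\dim V^N .
\end{align*}
So $\dim I+\dim\Lambda=\dim H$, and hence $I=\Lambda^\perp$. Thus $\Lambda^\perp/\Lambda=H^1(\ol X_j,V)$, with $\phi_j$ acting as Frobenius. The claim follows from Lemma \ref{dickson} and \eqref{s-fixed}.

\medskip\noindent\emph{Step 5: conclusion.}
By \eqref{same-h} and Theorem \ref{DT}, we may change the identification of $\pi_1(\ol C_2)$ with $S$ by an element of $\Gamma$ so that $f_1=f_2=f$. This keeps $\phi_2$ in $\theta_\sigma\Gamma$. Then $\phi_2=\phi_1\gamma$ with $\gamma\in\Gamma$. Since $f\circ\phi_1=tft^{-1}=f\circ\phi_2$, we have $\gamma\in\Gamma_f$. By Lemma \ref{dickson}, \eqref{D-gamma}, Lemma \ref{additive}(2) and \eqref{same-eps},
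\[D(\phi_2)-D(\phi_1)=D(\gamma)=\tau(\phi_2,f,t)(\eps_V)-\tau(\phi_1,f,t)(\eps_V)=0 .\]
With Step 4, this proves the proposition.
\end{proof}

\section{From the moments to the measure}\label{s-inversion}

In this section $\Sigma$ is finite. Let $\pi_i$ be a sequence of random small oriented fibered groups, with parameters $u_i\to u$. We call the sequence \emph{good} if each $\pi_i$ is almost surely admissible and
\[\E\,|\Sur(\pi_i,(G,\tau))|\to m(G)\]
for every $(G,\tau)$ of finite type.

\subsection{Relative moments}

For a surjection $E\to G$ of groups of finite type, put
\[R(E,\tau)=\frac{m(E)}{m(G)}\cdot\#\{\text{orientations of $E$ that push forward to }\tau\}.\]
In a good sequence, this is the limiting average number of surjective lifts to $E$ of a surjection $\pi_i\to(G,\tau)$.

\begin{lemma}\label{relative}
Let $A$ be a direct sum of irreducible modules that satisfy \textup{(A1)}. Let $G'$ be the fiber product over $G$ of minimal extensions $E_1,\dots,E_r$ with non-abelian kernels, where repetitions and $r=0$ are allowed. Then
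\[R(A\rtimes G',\tau)=|Z^1(G,A)|\cdot|\Theta_G(A)|\cdot\prod_{j=1}^r|\Aut_G(E_j)|\,\lambda_{E_j}(\tau).\]
\end{lemma}

\begin{proof}
First let $r=0$, and put $E=A\rtimes G$. Since $E\to G$ splits, $\tau$ has $|H^3(E,\mu)|/|H^3(G,\mu)|$ lifts, and the differentials into the bottom row of the Hochschild--Serre spectral sequence vanish.

The group $H^2(A,\mu)$ is the group of alternating pairings on $A$. Any class in $H^2(E,\mu)$ can be changed by an inflated class so that it vanishes on $G$. It is then the class of $\cH\rtimes G$ for a theta group $\cH$. So the image of $H^2(E,\mu)$ in $H^2(A,\mu)$ is $\Theta_G(A)$, and
\[|H^2(E,\mu)|=|H^2(G,\mu)|\cdot|H^1(G,A^*)|\cdot|\Theta_G(A)| .\]
We also have $\Hom_E(N_E,\mu)=H^0(G,A^*)\times\Hom_G(N,\mu)$. Now \eqref{mG} and (A1) give
\[R(E,\tau)=\frac{|A|\,|H^1(G,A^*)|}{|H^0(G,A^*)|}\,|\Theta_G(A)|=|Z^1(G,A)|\cdot|\Theta_G(A)| .\]

Next let $A=0$. The kernel $P=\prod P_j$ of $G'\to G$ is perfect. So $\Hom_{G'}(N_{G'},\mu)=\Hom_G(N,\mu)$, and there is an exact sequence
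\[0\to H^2(G,\mu)\to H^2(G',\mu)\to H^2(P,\mu)^G\xrightarrow{d_3}H^3(G,\mu)\to H^3(G',\mu).\]
Let $J$ be the image of $d_3$. The orientation $\tau$ lifts to $G'$ if and only if $\tau(J)=0$. In that case it has $|J|\,|H^3(G',\mu)|/|H^3(G,\mu)|$ lifts, and \eqref{mG} gives $R(G',\tau)=|P|\,|H^2(P,\mu)^G|$. Finally, $H^2(P,\mu)=\bigoplus H^2(P_j,\mu)$, and $J$ is the sum of the corresponding subgroups for the $E_j$. This proves the formula when $A=0$.

In general, apply the first case to $G'$ with each lift of $\tau$. Since $P$ is perfect, the groups $H^0$ and $H^1$ of $A$ and $A^*$ are the same for $G'$ as for $G$. On a theta group for $A$, the group $P$ acts through the abelian group $\Hom(A,\mu)$, and so it acts trivially. Hence $\Theta_{G'}(A)=\Theta_G(A)$, and the formula follows.
\end{proof}

\subsection{The probability of having no lifts}

Let $\rho\colon\pi\to G$ be a surjection. For an irreducible module $V$, put $y_V=h^1(\pi,V)-h^1(G,V)$. For a minimal extension $E$ with non-abelian kernel, let $z_E$ be the number of surjective lifts of $\rho$ to $E$, divided by $|\Aut_G(E)|$. Both are nonnegative integers, and $y_V=0$ exactly when $\rho$ has no surjective lift to $V\rtimes G$.

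\begin{prop}\label{local}
Let $\pi_i$ be a good sequence, and let $(G,\tau)$ have finite type. Let $\cV$ be a finite set of irreducible modules satisfying \textup{(A1)} and \textup{(A3)}, no two of which are isomorphic or dual to each other. Let $\cE$ be a finite set of pairwise non-isomorphic minimal extensions with non-abelian kernels. Then the expected number of $\rho\in\Sur(\pi_i,(G,\tau))$ such that $y_V=0$ for all $V\in\cV$ and $z_E=0$ for all $E\in\cE$ tends to
\[m(G)\prod_{V\in\cV}w_V\prod_{E\in\cE}e^{-\lambda_E(\tau)}.\]
\end{prop}

\begin{proof}
Give each pair $(\pi_i,\rho)$ the weight of $\pi_i$, and normalize to get a probability measure. The normalizing factor tends to $m(G)$. We first compute the mixed moments of the $y_V$ and $z_E$ under these measures.

Let $K=\ker\rho$ and $A=\bigoplus_{V\in\cV}V^{k_V}$. Lifts of $\rho$ to $A\rtimes G$ are cocycles in $Z^1(\pi,A)$. Restriction to $K$ has kernel $Z^1(G,A)$, and its image is isomorphic to $\bigoplus_V(\kappa_V^{y_V})^{k_V}$. A lift is surjective exactly when, for each $V$, its $k_V$ components in $\kappa_V^{y_V}$ are linearly independent. So the number of surjective lifts is $|Z^1(G,A)|\prod_VI_{k_V}(y_V)$, where, with $Q=Q_V$,
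\[I_k(y)=\prod_{j=0}^{k-1}(Q^y-Q^j).\]

Let $G'$ be the fiber product of $k_E$ copies of each $E\in\cE$. Surjective lifts to the factors are jointly surjective exactly when their kernels are distinct, since the factors have non-abelian minimal normal kernels. So the number of surjective lifts to $G'$ is $\prod_E|\Aut_G(E)|^{k_E}(z_E)_{k_E}$, where $(z)_k$ is the falling factorial.

An abelian group and a perfect group have no nontrivial common quotient. So a surjective lift to $A\rtimes G'$ is the same as a pair of surjective lifts to $A\rtimes G$ and to $G'$. By Lemmas \ref{relative} and \ref{theta},
\begin{equation}\label{mixed}
\E\Big[\prod_VI_{k_V}(y_V)\prod_E(z_E)_{k_E}\Big]\longrightarrow\prod_V|\Theta_G(V^{k_V})|\prod_E\lambda_E(\tau)^{k_E}.
\end{equation}

The functions inside the expectation span the polynomials in the $Q_V^{y_V}$ and the $z_E$. So the joint laws are tight, and each such polynomial is uniformly integrable. Hence every subsequential limit law has exactly the moments in \eqref{mixed}. Moreover, if $V$ is a theta module for $G$, then (A3) for $\pi_i$ and for $(G,\tau)$ shows that $y_V$ is even.

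It remains to compute the probability that all the variables vanish under such a limit law. For each variable we expand the indicator function of $0$ as a series. We check that the series converges absolutely when each term is replaced by its expectation. As the right side of \eqref{mixed} is a product, Fubini's theorem then lets us multiply the answers.

For $z=z_E$ we use $\mathbf 1_{z=0}=\sum_k(-1)^k(z)_k/k!$. This gives $e^{-\lambda_E(\tau)}$.

For $y=y_V$, write $x=Q^{-1}$ and $(x;x)_k=\prod_{j=1}^k(1-x^j)$. We use Euler's identities
\[\sum_k\frac{(-T)^kx^{k(k+1)/2}}{(x;x)_k}=\prod_{j\geq1}(1-Tx^j),\qquad\sum_k\frac{(-T)^k}{(x;x)_k}=\prod_{j\geq0}(1+Tx^j)^{-1}.\]
The first converges absolutely for all $T$, and the second for $|T|<1$.

Suppose that $V$ is not a theta module. The $q$-binomial theorem gives
\[\mathbf 1_{y=0}=\sum_k\frac{(-1)^kx^{k(k+1)/2}}{(x;x)_k}I_k(y).\]
By Lemma \ref{theta}, $\E\,I_k(y)$ is $1$, $Q^{k^2/2}$ or $Q^{k(k-1)/2}$. In the first case we get the first identity with $T=1$. In the other two cases we get the second identity with $T=x^{1/2}$ and $T=x$ respectively. In each case the sum is $w_V$.

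Suppose that $V$ is a theta module, so that $\E\,I_k(y)=Q^{k(k+1)/2}$. Then
\[\E\,Q^{ky}=\sum_j\binom kj_{\!Q}\E\,I_j(y)=\prod_{j=1}^k(1+Q^j).\]
Put
\[\Phi(T)=\prod_{j\geq1}(1-Tx^{2j})=\sum_k\frac{(-T)^kx^{k(k+1)}}{(x^2;x^2)_k}.\]
Since $y$ is even, we have $\mathbf 1_{y=0}=\Phi(Q^y)/\Phi(1)$. Taking expectations term by term gives the absolutely convergent series
\[\frac1{\Phi(1)}\sum_k\frac{(-1)^kx^{k(k+1)/2}}{(x;x)_k}=\prod_{j\geq1}\frac{1-x^j}{1-x^{2j}}=w_V.\qedhere\]
\end{proof}

\subsection{Convergence at each level}

\begin{prop}\label{level}
Let $\pi_i$ be a good sequence. For every $G$ of level $n$ and finite type, $\Prob(\pi_i^{[n]}\cong G)$ tends to the right side of \eqref{formula}. For fixed $n$, these limits sum to $1$.
\end{prop}

\begin{proof}
The quantity $|\Aut(G)|\Prob(\pi_i^{[n]}\cong G)$ is the expected number of surjections $\rho\colon\pi_i\to G$ that have no surjective lift to a minimal extension of level $n$. We sort these by the orientation $\tau$ which they induce. By Lemma \ref{adm-levels}, only $n$-admissible $\tau$ occur.

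Fix such a $\tau$, and let $\rho\in\Sur(\pi_i,(G,\tau))$. If $E_\alpha$ is a non-split minimal extension of level $n$, then $\tau(\alpha\cup\beta)\ne0$ for some $\beta$. So $\rho^*\alpha\neq0$, and $\rho$ does not lift to $E_\alpha$. Hence $\rho$ is counted exactly when $y_V=0$ for all $V\in\cV_n(G)$ and $z_E=0$ for all $E\in\cE_n(G)$.

By (A1) for $\pi_i$ and for $G$, we have $y_V=y_{V^*}$. So by Lemma \ref{dual-closed} it suffices to take one $V$ from each dual pair. Proposition \ref{local} now gives \eqref{formula}.

For the last claim we show, by induction on $j$, that the laws of $\pi_i/N_j$ are tight. Here $N_j$ is the series that defines $\pi_i^{[n]}$. A given $G$ of finite type has finitely many minimal extensions with kernel of order at most $n$. The total number $B$ of surjections from $\pi_i$ onto these has bounded expectation for large $i$. If $\pi_i/N_j\cong G$, then $|N_j/N_{j+1}|\le n^B$. There are finitely many fibered groups with $|N|$ bounded, so Markov's inequality gives the inductive step.
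\end{proof}

\section{Proofs of the main theorems}\label{s-proofs}

\begin{proof}[Proof of Theorems \ref{measure} and \ref{distribution}]
The group $\pi^{[n]}$ and the right side of \eqref{formula} involve only primes up to $n$. So when we consider finitely many levels, we may assume that $\Sigma$ is finite. As $u$ is a unit, $q_i$ is then prime to $\Sigma$ for large $i$.

Suppose that Theorem \ref{distribution}(1) fails when $\nu_u(U)$ is replaced by the right side of \eqref{formula}. There are only countably many $(G,\tau)$ of finite type. So by Corollary \ref{curve-moments} and a diagonal argument, we can choose $g_k\to\infty$ and $i_k\to\infty$ such that all the moments of $\pi(X_{g_k,q_{i_k}})$ converge to the numbers $m(G)$, while the probability of $U$ stays away from \eqref{formula}. By Corollary \ref{is-adm} this sequence is good, which contradicts Proposition \ref{level}.

The same argument proves (2). The inner limit there exists because, for fixed $g$, the group $\pi(M)^{[n]}$ depends only on the image of the monodromy in a finite quotient of the mapping class group.

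By Dirichlet's theorem, a sequence $q_i$ as in (1) exists for every $u$. So by Proposition \ref{level} the numbers \eqref{formula} define probability measures at each level, and these are compatible as $n$ varies. Kolmogorov's extension theorem gives a unique measure $\nu_u$ on $\cP$.

Finally, the right side of \eqref{formula} is positive exactly when $G$ has an $n$-admissible orientation. So Lemma \ref{adm-levels} identifies the support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
Suppose $\pi(X_i)\to G$. For each $n$ we have $G^{[n]}\cong\pi(X_i)^{[n]}$ for large $i$. By Corollary \ref{is-adm}, Lemma \ref{adm-levels} and \S\ref{ss-vary}, the group $G^{[n]}$ has an $n$-admissible orientation. So $G$ has an admissible orientation, by Lemma \ref{adm-levels} again. The same argument applies to $3$-manifolds.

Conversely, suppose that $G$ has an admissible orientation. By Theorems \ref{measure} and \ref{distribution}, for each $n$ and all large $i$ there is a curve $X$ over $\F_{q_i}$ with $\pi(X)^{[n]}\cong G^{[n]}$. A diagonal choice gives the sequence $X_i$.

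For mapping tori we use in addition that $M_{g,L}$ is hyperbolic with probability tending to $1$ as $L\to\infty$. This holds because the monodromy is pseudo-Anosov with probability tending to $1$ \cite{Ma}, and Thurston's hyperbolization theorem then applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
Let $\Sigma$ be the set of primes up to $n$. The set $\cQ_n(\pi_1(X))$ is determined by $\pi(X)^{[n]}$. Call $\cQ$ \emph{allowed} if $\cQ=\cQ_n(G)$ for a group $G$ of level $n$ and finite type that has an $n$-admissible orientation for $u=1$.

Clearly (c) implies (b). By Corollary \ref{is-adm} and Lemma \ref{adm-levels}, (b) implies that $\cQ$ is allowed. As in the last proof, an allowed $\cQ$ satisfies (c).

An allowed $\cQ$ also satisfies (a) for all $q\equiv1\bmod m$, if $m$ is sufficiently divisible. Otherwise there would be counterexamples $q_i\equiv1\bmod i!$. These tend to infinity, and they tend to $1$ in $\Z_\Sigma$, which contradicts Theorem \ref{distribution}(1). There are finitely many allowed $\cQ$, so one $m$ works for all of them.

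It remains to show that (a) implies that $\cQ$ is allowed, with $m$ independent of the curve. Let $G=\pi(X)^{[n]}$. Its orientation $\tau$ is $n$-admissible for $u=q$. The exponent of $N$ divides $(n!)^n$. By a theorem of Mann \cite{Mann}, the exponent of the commutator subgroup of a finite group is bounded in terms of the exponent of its central quotient. Applied to a Schur cover, this bounds the exponent of $H_2(N,\Z)$ in terms of $n$. By \eqref{wang}, there is therefore an integer $a$, depending only on $n$ and with prime factors in $\Sigma$, that kills $H^2(G,\Q/\Z)$ for the trivial action.

Put $r=a\,(n!)^2$, and suppose that $q\equiv1\bmod r$. Then $\mu[r]=\Z/r$, with the trivial action. The kernel of $H^3(G,\Z/n!)\to H^3(G,\Q/\Z)$ is the image of $H^2(G,\Q/\Z)$ under the Bockstein map. This kernel dies in $H^3(G,\Z/r)$, because $a$ divides $r/n!$. So the linear form that $\tau$ induces on $H^3(G,\Z/n!)$ factors through the image of this group in $H^3(G,\Q/\Z)$. Extend it to an orientation $\tau_1$ of $G$ for $u=1$.

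By \S\ref{ss-vary}, the conditions for $n$-admissibility depend only on $u\bmod(n!)^2$ and on the induced linear form on $H^3(G,\Z/n!)$. So $\tau_1$ is $n$-admissible, and $\cQ$ is allowed.
\end{proof}

\section{Examples}\label{s-examples}

\subsection{Covers of degree three}

\begin{proof}[Proof of Theorem \ref{intro-cubic}]
The cover gives a map $\pi_1(X)\to S_3=\Sp_2(\F_2)$. Let $V=\F_2^2$ be the corresponding module. The pushforward of $\F_2$ from $Y$ is $\F_2\oplus V$. So by \eqref{s-fixed}, the left side of the congruence is $s(X,V)$.

Let $S_3$ act on the quaternion group $Q_8$ as the group generated by the cyclic permutation of $i,j,k$ and the involution $(i,j,k)\mapsto(-j,-i,-k)$. Then $\cH=(Q_8\times\mu)/\{\pm1\}$ is a theta group for $V=Q_8/\{\pm1\}$.

The Lagrangians are the three lines in $V$, so the cover that parametrizes them is $Y$. Let $L$ be the line spanned by the image of $k$. The two splittings over $L$ send its generator to $\pm k\sqrt{-1}$. So $c_L=x+w$, where $w\in H^1(\F_q,\F_2)$ is the class of $-1$.

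On $Y$, the module $V$ is the extension of $\F_2$ by $\F_2$ with class $x$, so $\delta c_L=x\cup c_L$. We have $w^2=0$, since $H^2(\F_q,\F_2)=0$. Theorem \ref{parity} now gives
\[s(X,V)=\int_Yx(x+w)^2=\int_Yx^3=\int_Xx^3.\qedhere\]
\end{proof}

Suppose now that the geometric monodromy group is all of $S_3$. Then we have a surjection $\pi_1(X)\to G=S_3\times\Zh$, and $h^0(G,V)=h^1(G,V)=0$. If $\int_Xx^3=1$, then $y_V$ is odd. So the $S_3$-cover is \emph{always} dominated by an \'etale cover with group $V\rtimes S_3=S_4$.

The class $x^3$ has nonzero image in $H^3(S_3,\Q/\Z)$, so exactly half of the orientations of $G$ have $\tau(x^3)=0$. Proposition \ref{local} applies to these. Let $q\to\infty$, with $q$ prime to $6$, and then let $g\to\infty$. Among pairs of a curve and a geometrically connected \'etale $S_3$-cover, the proportion not dominated by an \'etale $S_4$-cover tends to
\[\frac12\prod_{i\geq1}(1+2^{-i})^{-1}=0.2097\ldots.\]

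\subsection{Curves without covers of small degree}

Take $G=\Zh$ and $\Sigma=\{2,3,5\}$ in Proposition \ref{local}. A curve has a geometrically connected \'etale cover over $\F_q$ of degree $2$, $3$, $4$ or $5$ if and only if $\pi(X)$ surjects onto one of the following minimal extensions of $\Zh$:
\begin{itemize}
\item $\F_\ell\rtimes\Zh$, for $\ell\in\{2,3,5\}$, with the generator acting by any $c\in\F_\ell^\times$;
\item $\F_4\rtimes\Zh$, with the generator acting by a primitive cube root of unity;
\item one of the two extensions of $\Zh$ by $A_5$.
\end{itemize}
Indeed, each of these gives such a cover. Conversely, the geometric monodromy group of such a cover has a chief factor at its top, and the chief factors of subgroups of $S_5$ are $\F_2$, $\F_3$, $\F_5$, $\F_2^2$ and $A_5$.

In the first case, duality exchanges the eigenvalues $c$ and $q/c$. The module $\F_4$ is unitary. Each extension by $A_5$ has $\lambda_E=60\cdot2/120=1$.

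Put $C_\ell=\prod_{i\geq1}(1+\ell^{-i})^{-1}$. As $q\to\infty$ with $q\equiv1\bmod30$, and then $g\to\infty$, the probability that a curve has no such cover tends to
\[e^{-2}\,C_2\,C_3^2\,C_5^2\prod_{i\geq1}\frac{1-5^{-i}}{1+2^{1-2i}}=0.0063\ldots.\]
This is also the limiting probability that a random mapping torus has no cover of degree $2$, $3$, $4$ or $5$ in which the preimage of the fiber is connected.

\begin{thebibliography}{LWZB}

\bibitem[AV]{AV} A. Abdurrahman and A. Venkatesh, \emph{Symplectic $L$-functions and symplectic Reidemeister torsion (mod squares)}, arXiv:2303.13436.

\bibitem[Ac]{Ac} J. Achter, \emph{The distribution of class groups of function fields}, J. Pure Appl. Algebra \textbf{204} (2006).

\bibitem[CSZ]{CSZ} S. Carmeli, M. Shusterman and S. Zehavi, \emph{Arithmetic Wu formulas and the generalized Hecke theorem}, arXiv:2606.06008.

\bibitem[De]{De} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, in Modular functions of one variable II, Lecture Notes in Math. \textbf{349}, Springer, 1973.

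\bibitem[DM]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[DT]{DT} N. Dunfield and W. Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. \textbf{166} (2006).

\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[FW]{FW} E. Friedman and L. Washington, \emph{On the distribution of divisor class groups of curves over a finite field}, in Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem, II}, Invent. Math. \textbf{118} (1994).

\bibitem[JZ]{JZ} A. Jaikin-Zapirain, \emph{Recognition of being fibered for compact $3$-manifolds}, Geom. Topol. \textbf{24} (2020).

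\bibitem[KS]{KS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS Colloquium Publications \textbf{45}, 1999.

\bibitem[KMR]{KMR} Z. Klagsbrun, B. Mazur and K. Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. \textbf{178} (2013).

\bibitem[LST]{LST} M. Lipnowski, W. Sawin and J. Tsimerman, \emph{Cohen--Lenstra heuristics and bilinear pairings in the presence of roots of unity}, arXiv preprint, 2020.

\bibitem[LT]{LT} M. Lipnowski and J. Tsimerman, \emph{Cohen--Lenstra heuristics for \'etale group schemes and symplectic pairings}, Compos. Math. \textbf{155} (2019).

\bibitem[LWZB]{LWZB} Y. Liu, M. M. Wood and D. Zureick-Brown, \emph{A predicted distribution for Galois groups of maximal unramified extensions}, Invent. Math. \textbf{237} (2024).

\bibitem[Li]{Li} C. Livingston, \emph{Stabilizing surface symmetries}, Michigan Math. J. \textbf{32} (1985).

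\bibitem[Mah]{Ma} J. Maher, \emph{Random walks on the mapping class group}, Duke Math. J. \textbf{156} (2011).

\bibitem[Man]{Mann} A. Mann, \emph{The exponents of central factor and commutator groups}, J. Group Theory \textbf{10} (2007).

\bibitem[Mi]{Mi} J. Milnor, \emph{Groups which act on $S^n$ without fixed points}, Amer. J. Math. \textbf{79} (1957).

\bibitem[MS]{MS} A. Morgan and A. Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, arXiv:2103.08530.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[PR]{PR} B. Poonen and E. Rains, \emph{Self cup products and the theta characteristic torsor}, Math. Res. Lett. \textbf{18} (2011).

\bibitem[PS]{PS} B. Poonen and M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. \textbf{150} (1999).

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

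\bibitem[SW1]{SW1} W. Sawin and M. M. Wood, \emph{Finite quotients of $3$-manifold groups}, Invent. Math. \textbf{237} (2024), 349--440.

\bibitem[SW2]{SW2} W. Sawin and M. M. Wood, \emph{Distributions of unramified extensions of global fields}, arXiv:2602.21032.

\bibitem[Sw]{Sw} R. Swan, \emph{Periodic resolutions for finite groups}, Ann. of Math. \textbf{72} (1960).

\bibitem[Wo]{Wo} M. M. Wood, \emph{Probability theory for random groups arising in number theory}, arXiv:2301.09687.

\end{thebibliography}

\end{document}
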